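\documentclass[11pt]{report}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[chapter]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\def\Q{\mathbb Q}\def\Z{\mathbb Z}\def\R{\mathbb R}\def\C{\mathbb C}\def\A{\mathbb A}
\def\cS{\mathcal S}\def\cA{\mathcal A}\def\cE{\mathcal E}\def\cD{\mathcal D}\def\cM{\mathcal M}
\def\II{\mathrm{II}}\def\SO{\mathrm{SO}}\def\OO{\mathrm{O}}\def\GL{\mathrm{GL}}\def\SL{\mathrm{SL}}
\def\Spin{\mathrm{Spin}}\def\GSpin{\mathrm{GSpin}}\def\ee{\mathfrak e}
\def\ex{\medskip\noindent{\bf Example.\ }}
\def\nb{\medskip\noindent{\bf N.B.\ }}

\begin{document}
\title{Automorphic Forms of Singular Weight,\\ Lorentzian Lattices and Elliptic Cusp Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We describe all holomorphic automorphic forms of singular weight $k\ge2$ on $\OO(2,2k+2)$, for all arithmetic groups and with no condition on the zeros. They are spanned by the theta lifts of constants together with a second family of forms, attached to elliptic newforms of weight $k$. The denominator function of the fake monster Lie algebra belongs to the second family and is attached to $\Delta$. Using Arthur's multiplicity formula we show that it is the first member of an infinite series: on the even unimodular lattice of signature $(2,2k+2)$ the singular weight forms with character $\det$ have the dimension of $S_k(\SL_2(\Z))$, and those with trivial character have the dimension of $M_k(\SL_2(\Z))$. Finally, we show that every automorphic product of singular weight $k$ is either a combination of lifts of constants or is attached to a single newform, up to twist.
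\end{abstract}

\chapter*{Notation}
\begin{tabular}{ll}
$\A$, $\A_f$ & The adeles and finite adeles of $\Q$;\\
$\cA$ & The adelic forms of singular weight;\\
$\chi$ & The character of $\Q\bigl(\sqrt{(-1)^k\det V}\bigr)$;\\
$\cE$ & The span of the theta lifts of constants;\\
$G$, $H$ & The groups $\GSpin(V)$ and $\GSpin(V_0)$;\\
$k$ & The singular weight, an integer $\ge2$;\\
$\nu$ & The spinor norm on $G$;\\
$P=MN$ & The stabilizer of an isotropic plane;\\
$P_1=M_1N_1$ & The stabilizer of an isotropic line;\\
$s_0$ & The number $(k+1)/2$;\\
$\cS$, $\cS^0$ & The singular weight forms; those without constant terms;\\
$V$, $V_1$, $V_0$ & Spaces of signature $(2,2k+2)$, $(1,2k+1)$, $(0,2k)$.
\end{tabular}

\addtocounter{chapter}{-1}
\chapter{Summary of Results}

The least weight that a non--constant holomorphic automorphic form on $\OO(2,n)$ can have is the {\it singular weight} $k=n/2-1$. The Fourier expansion of a form of this weight involves only the norm zero vectors of a Lorentzian lattice. The best known example is Borcherds' form of weight $12$,
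$$\Phi_{12}(Z)=\sum_{w}\det(w)\,\Delta\bigl((w\rho,Z)\bigr),$$
where $w$ runs over the reflection group of $\II_{1,25}$ and $\rho$ is its Weyl vector \cite{B1}. It is the denominator function of the fake monster Lie algebra.

Barnard \cite[Chapter 5]{Ba} searched for the singular weight forms that are denominator functions of Borcherds--Kac--Moody algebras. Those he found are built from $\eta$--products belonging to Conway's group, and he conjectured that all such algebras come from the fake monster. Most later work has also dealt with infinite products; see \cite{Sch,WW}, the classification on lattices splitting two hyperbolic planes in \cite{SWW}, and the finiteness theorem of \cite{LW}.

The space in which these products lie has not been understood. Singular Siegel modular forms are spanned by theta series \cite{Fr}. For $\OO(2,n)$ the general construction available is the additive theta lift of a constant vector--valued form \cite[Theorem 14.3]{B2}. Kiefer \cite{Ki} showed, under hypotheses on the lattice, that it gives the forms which restrict to Eisenstein series on the boundary. It does not give $\Phi_{12}$.

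We find all the singular weight forms for even $n\ge6$. Let $f$ be a newform of weight $k$, and let $\sigma$ be a Hecke eigenfunction on a genus of definite lattices of rank $2k$, with any level structure. Leaving aside central characters, we say that $f$ and $\sigma$ are {\it matched} if
\begin{equation}\label{match}
L(\sigma,s)=L(f,s)\,L(f,s+1)\cdots L(f,s+k-1)
\end{equation}
up to finitely many Euler factors. Our main result, Theorem \ref{main}, says the following.
\begin{quote}\it
Each matched pair gives non--zero forms of singular weight, as residues of Eisenstein series. These forms and the lifts of constants span all forms of singular weight, for all arithmetic groups.
\end{quote}
Matched pairs exist for even $k$ only if the determinant is a square, and for odd $k$ only if $f$ has complex multiplication.

In Chapter 2 we derive (\ref{match}) from the vanishing of the Fourier coefficients of non--zero norm. Chapter 3 shows that the lifts of constants account for all constant terms. Chapter 4 constructs the residues and completes the proof.

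In Chapter 5 we count matched pairs. For every eigenform $f$ of level $1$ and weight $k\equiv0\pmod4$ we obtain a singular weight form
$$\sum_\rho\sigma(\rho^\perp/\rho)\,f\bigl((\rho,Z)\bigr),$$
summed over primitive norm zero vectors of $\II_{1,2k+1}$, which changes sign under all reflections. Thus the sum side of the fake monster denominator formula has analogues in dimensions $34,42,50,\dots$, although the product side has none \cite{WW}.

In Chapter 6 we return to products. We show that a singular weight product cannot mix the two families, and cannot involve two newforms that are not twists of one another. This gives a reason, valid for all lattices, for the appearance of Hecke eigenforms among the $\eta$--products of \cite{Ba,Ma}.

Several ingredients are borrowed. The identity of Lemma \ref{exchange} is a root exchange in the sense of \cite{GRS}, and the use of Fourier--Jacobi coefficients to study small representations follows \cite{We}. Residues of the kind used in Chapter 4 are familiar for quasi--split groups \cite{JLZ}. Solutions of (\ref{match}) in level $1$ occur in \cite{BFW,Ik,CL}.

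Three limits should be stated. We do not treat odd $n$, where the weight is half--integral. We do not prove Barnard's conjecture. The main theorem is unconditional and holds for every quadratic space, but the count in Chapter 5 rests on Arthur's classification and is carried out only for spaces that are quasi--split at all primes.

\chapter{Introduction}

This chapter fixes definitions and collects the standard facts we need.

\section{Singular Weight Forms}

Let $V$ be a rational quadratic space of signature $(2,2k+2)$ with $k\ge2$, and put $Q(x)=(x,x)/2$. By Meyer's theorem
$$V=\langle e_1,e_1'\rangle\oplus V_1,\qquad V_1=\langle e_2,e_2'\rangle\oplus V_0,$$
where $e_i,e_i'$ have norm zero, $(e_i,e_i')=1$, and $V_0$ is negative definite of dimension $2k$. The cone
$$\cD=\{z\in V\otimes\C:(z,z)=0,\ (z,\bar z)>0\}$$
has two components. Let $\cD^+$ be the one containing $z_0=e_1+e_1'+i(e_2+e_2')$. A superscript $+$ on a group denotes the subgroup preserving $\cD^+$.

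Let $\cS$ be the space of holomorphic functions on $\cD^+$ that are homogeneous of degree $-k$ and invariant under some subgroup of finite index in $\OO^+(L)$, for a lattice $L\subset V$. This includes forms with characters. The rational group $\OO^+(V)$ acts on $\cS$.

The Fourier expansion of $F\in\cS$ at any cusp is supported on vectors of norm zero \cite[Section 3]{B1}. Let $x_1,x_2$ be a basis of a rational isotropic plane, oriented so that $\tau=(z,x_2)/(z,x_1)$ lies in the upper half plane. In the expansion at $x_1$, the terms indexed by multiples of $x_2$ add up to $(z,x_1)^{-k}f(\tau)$, where $f$ is a holomorphic modular form of weight $k$. We call $f$ a {\it boundary value} of $F$. Every Fourier coefficient appears in a boundary value, so the boundary values determine $F$. Let $\cS^0$ be the subspace of forms whose boundary values are all cusp forms. Equivalently, their constant terms vanish at all cusps.

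The letter $\pi$ will denote the unitary cuspidal representation of $\GL_2(\A)$ generated by a newform of weight $k$, and $[\pi]$ its class under twisting by Dirichlet characters. The space of weight $k$ cusp forms on all congruence subgroups is a direct sum of spaces $S_k[\pi]$, where $S_k[\pi]$ is spanned by the $\GL_2^+(\Q)$--translates of the newforms in $[\pi]$. Let $\cS[\pi]$ be the space of $F\in\cS$ with all boundary values in $S_k[\pi]$. The spaces $\cS[\pi]$ are stable under $\OO^+(V)$, and their sum is direct.

\section{Adelic Forms}

Let $G=\GSpin(V)$, let $C\cong\GL_1$ be the kernel of $G\to\SO(V)$, and let $\nu$ be the spinor norm. The stabilizer of $\langle e_1,e_2\rangle$ is $P=MN$. We fix an isomorphism $M\cong\GL_2\times H$, where $H=\GSpin(V_0)$ and $\GL_2$ acts on $\langle e_1,e_2\rangle$ in the standard way. The modulus character of $P$ is $|\det|^{2k+1}$. The stabilizer of $\Q e_1$ is $P_1=M_1N_1$, and $a$ denotes the character by which it acts on $e_1$.

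Let $\cA$ be the space of functions $F(z,g)$ on $G(\Q)\backslash(\cD\times G(\A_f))$ that are holomorphic and homogeneous of degree $-k$ in $z$, and right invariant under an open subgroup. We identify $F$ with the automorphic form $F(g_\infty z_0,g_f)$ on $G(\A)$. The space $\cA$ is an admissible representation of $G(\A_f)$, stable under twisting by $\eta\circ\nu$ for Hecke characters $\eta$ of finite order.

The {\it components} $F(\cdot,g)|_{\cD^+}$ lie in $\cS$. Conversely, $\Spin(V)$ has the congruence subgroup property \cite{Kn}, and $G(\Q)^+\cap K\subset\Spin(V)$ for every compact subgroup $K$ of $G(\A_f)$. So every element of $\cS$ extends by zero to an element of $\cA$. The forms with all components in $\cS^0$ make up the subrepresentation $\cA^0$ on which the constant term $F_{N_1}$ vanishes.

The constant term $F_N$ collects the boundary values, so it determines $F$. For $g\in G(\A_f)$, the function $|\det m|^{-k/2}F_N(mg)$ on $\GL_2(\A)\times H(\A)$ is a holomorphic modular form of weight $k$ in the first variable, and is invariant under $H(\R)$ in the second.

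On each component, $F_{N_1}$ is a multiple of $(z,e_1)^{-k}$. It is therefore left invariant under $\Spin(V_1)(\R)$ and, by strong approximation, under $\Spin(V_1)(\A)$. Hence
\begin{equation}\label{const}
F_{N_1}\in\bigoplus_{\mu,\eta}I(\mu)\otimes(\eta\circ\nu).
\end{equation}
Here $\mu,\eta$ are Hecke characters of finite order, and $I(\mu)$ is the space of smooth functions on $G(\A_f)$ transforming on the left under $P_1(\A_f)$ by $\mu(a)|a|^k$.

\begin{lemma}\label{L2}
Every $F\in\cA$ is square integrable modulo the centre and orthogonal to all cusp forms. In particular $\cA$ is a direct sum of irreducible representations.
\end{lemma}
\begin{proof}
The simple relative roots are $\varepsilon_1-\varepsilon_2$ and $\varepsilon_2$, and half the sum of the positive roots is $(k+1)\varepsilon_1+k\varepsilon_2$. The constant term along $P_1$ has no cuspidal part. The normalized exponent along $P$ is $-s_0(\varepsilon_1+\varepsilon_2)$, where $s_0=(k+1)/2$. Along $P\cap P_1$ it is $-\varepsilon_1-k\varepsilon_2$. Both are strictly negative combinations of the simple roots, so Langlands' criterion \cite[I.4.11]{MW} applies. The cuspidal projection of $F$ is again holomorphic of weight $k$. It has no constant term along $N$, so it is zero.
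\end{proof}

\section{Matched Pairs}

A {\it pair} $(\pi,\sigma)$ consists of a representation $\pi$ as above and an irreducible space $\sigma$ of automorphic forms on $H(\A)$ that are invariant under $H(\R)$. Since $V_0$ is definite, the forms of a given level on $H$ are functions on a finite set.

For almost all $p$ the representation $\pi_p\otimes\sigma_p$ of $M(\Q_p)$ is unramified. Twist it by $\xi\circ\nu$, with $\xi$ unramified and unitary, so that $C(\Q_p)$ acts trivially. It becomes a representation of $\GL_2(\Q_p)\times\SO(V_0)(\Q_p)$. Its Satake parameter consists of two numbers $\alpha,\beta$ and an element $t\in\OO_{2k}(\C)$ with $\det t=\chi(p)$. By Deligne's theorem $|\alpha|=|\beta|=1$. The other choice of $\xi$ changes the signs of $\alpha$, $\beta$ and $t$.

\begin{definition}
The pair $(\pi,\sigma)$ is {\it matched} if, for almost all $p$, the eigenvalues of $t$ are
$$\alpha p^{(k-1)/2-i},\quad\beta p^{(k-1)/2-i}\qquad(0\le i\le k-1).$$
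\end{definition}

If $\sigma$ comes from $\SO(V_0)$ then no twist is needed, and this is condition (\ref{match}).

\begin{lemma}\label{cm}
Let $(\pi,\sigma)$ be matched. Then $\{\alpha,\beta\}=\{\alpha^{-1},\beta^{-1}\}$ for almost all $p$. If $k$ is even then $\chi=1$. If $k$ is odd then $\pi\cong\pi\otimes\chi$.
\end{lemma}
\begin{proof}
The eigenvalues of $t$ are stable under inversion, which gives the first claim. So $\alpha\beta=\pm1$, and $\chi(p)=\det t=(\alpha\beta)^k$. For even $k$ this is $1$. For odd $k$ and $\chi(p)=-1$ we get $\{\alpha,\beta\}=\{1,-1\}$. Strong multiplicity one then gives $\pi\cong\pi\otimes\chi$.
\end{proof}

\chapter{The Boundary Relation}

In this chapter we show that the $\GL_2$ part of the constant term $F_N$ determines the Hecke eigenvalues of its $H$ part.

\section{The Set Up}

For $e$ of norm zero and $v\perp e$, let $u(e,v)$ be the unipotent element of $G$ acting by
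$$x\longmapsto x+(x,e)v-(x,v)e-Q(v)(x,e)e.$$
Let $\psi$ be the standard character of $\Q\backslash\A$. For $F\in\cA$ and $\lambda\in V_1$ put
$$F_\lambda(g)=\int_{V_1\backslash V_1(\A)}F(u(e_1,v)g)\,\psi(-(\lambda,v))\,dv.$$
This vanishes unless $Q(\lambda)=0$. If $\gamma\in G(\Q)$ fixes $e_1$ and $e_1'$ then $F_{\gamma\lambda}(\gamma g)=F_\lambda(g)$.

Let $w\in\SL_2(\Q)\subset M(\Q)$ send $e_1$ to $e_2$ and $e_2$ to $-e_1$. Let $w_2\in G(\Q)$ fix $e_1,e_1'$, exchange $e_2$ with $e_2'$, and act on $V_0$ by a reflection.

\begin{lemma}\label{exchange}
The function $W=F_{e_2}$ is the Whittaker coefficient of $F_N$ along $\GL_2$. For all $g\in G(\A)$,
\begin{equation}\label{global}
\int_{V_0(\A)}W\bigl(w_2u(e_2,x)g\bigr)\,dx=W(w_2wg),
\end{equation}
and the integral converges absolutely.
\end{lemma}
\begin{proof}
The centre of $N$ consists of the elements $u(e_1,ye_2)$, which commute with $w$. For $m=0,1$ put
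$$J_m(g)=\int_{\Q\backslash\A}F(u(e_1,ye_2)g)\psi(-my)\,dy=\sum_{(\lambda,e_2)=m}F_\lambda(g).$$
Then $J_m(wg)=J_m(g)$.

The norm zero vectors of $V_1$ orthogonal to $e_2$ are the multiples of $e_2$. So $J_0$ is left invariant under $u(e_1,V_0(\A))$. Conjugating by $w$, it is also invariant under $u(e_2,V_0(\A))$. Hence $J_0=F_N$, which proves the first claim.

The norm zero vectors with $(\lambda,e_2)=1$ are $u(e_2,x)e_2'=e_2'+x-Q(x)e_2$ for $x\in V_0$. This has two consequences:
$$J_1(g)=\sum_{x\in V_0}F_{e_2'}(u(e_2,x)g),\qquad
\int_{V_0\backslash V_0(\A)}J_1(u(e_1,x)g)\,dx=F_{e_2'}(g).$$
Now integrate $J_1(u(e_2,x)g)=J_1(u(e_1,-x)wg)$ over $V_0\backslash V_0(\A)$. The right side gives $F_{e_2'}(wg)$. The left side unfolds to the integral of $F_{e_2'}(u(e_2,x)g)$ over $V_0(\A)$. This converges absolutely because the Fourier series converges absolutely and locally uniformly. Finally $F_{e_2'}(g)=W(w_2g)$.
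\end{proof}

\section{The Local Calculation}

Let $F$ generate an irreducible subrepresentation of $\cA$. For almost all $p$ it is fixed by the standard hyperspecial subgroup $K_p$, which contains $w$ and $w_2$, and it is a Hecke eigenfunction. Fix such a $p$. Multiply all functions on $G(\Q_p)$ by an unramified unitary character $\xi\circ\nu$, so that they descend to $\SO(V)(\Q_p)$. This does not affect (\ref{global}).

The function $|\det|^{-k/2}F_N$ is a finite sum of eigenfunctions for the spherical Hecke algebra of $M(\Q_p)$. We say that their Satake parameters $(\alpha,\beta;t)$ {\it occur} in $F_N$. Here the $\GL_2$ part may be an Eisenstein series.

\begin{theorem}\label{relation}
Suppose that $(\alpha,\beta;t)$ occurs in $F_N$. Put $\omega=\alpha\beta$ and
$$A(Y)=\det(1-tY),\qquad B(Y)=(1-Y/\alpha)(1-Y/\beta).$$
Then
\begin{equation}\label{rel}
\frac{A(Y/p)}{A(Y)}=\frac{B\bigl(p^{-(k+1)/2}Y\bigr)}{B\bigl(\omega^{-1}p^{(k-1)/2}Y\bigr)}.
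\end{equation}
\end{theorem}
\begin{proof}
The eigenvalues of the Satake parameter of $F$ are those of $t$, together with $(\alpha p^{s_0})^{\pm1}$ and $(\beta p^{s_0})^{\pm1}$. For holomorphic forms of weight $k$ we have $|\alpha|,|\beta|\ge p^{-(k-1)/2}$, so $|\alpha p^{s_0}|,|\beta p^{s_0}|>1$. Thus $t$ determines $\{\alpha,\beta\}$ among the parameters that occur, and we may index the eigenfunctions by $t$.

Write $W=\sum_tW_t$ accordingly, with each $W_t$ left invariant under $N(\A)$ and right invariant under $K_p$. Each $W_t$ is non--zero, because a non--zero modular form of weight $k$ is not constant.

Fix $g'\in G(\A^p)$, where $\A^p$ denotes the adeles away from $p$. Define two functions of $g\in G(\Q_p)$ by
$$W'(g)=\int_{V_0(\A^p)}W\bigl(g,\,w_2u(e_2,x)g'\bigr)\,dx,\qquad W''(g)=W(g,\,w_2wg').$$
They decompose in the same way as $W$, since the projections are given by Hecke operators of $M(\Q_p)$. Equation (\ref{global}) reads
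\begin{equation}\label{local}
\int_{V_0(\Q_p)}W'\bigl(w_2u(e_2,x)g\bigr)\,dx=W''(w_2wg).
\end{equation}

Let $d(j,i)=\mathrm{diag}(p^j,p^i)\in\GL_2(\Q_p)$. Define $b_r$ by $\sum b_rX^r=1/B(\omega X)$, with $b_r=0$ for $r<0$. For $h\in\SO(V_0)(\Q_p)$ the formula for spherical Whittaker functions on $\GL_2$ gives
\begin{equation}\label{whit}
W'_t(d(j,i)h)=p^{-k(i+j)/2-(j-i)/2}\,\omega^i\,b_{j-i}\,W'_t(h),
\end{equation}
and the same holds for $W''_t$.

Use the Iwasawa decomposition of $\SO(V_1)(\Q_p)$ to write
$$w_2u(e_2,x)\in u(e_2,V_0(\Q_p))\;d(0,i(x))\,h(x)\,K_p,\qquad i(x)\ge0.$$
Integration of right translation by $h(x)$ over the compact set $\{i(x)=i\}$ is a spherical Hecke operator of $\SO(V_0)(\Q_p)$. Let $c_i$ be its eigenvalue at $t$. The Gindikin--Karpelevich formula \cite{La} for the Levi subgroup $\GL_1\times\SO(V_0)$ of $\SO(V_1)$ says that
\begin{equation}\label{GK}
\sum_{i\ge0}c_i\,p^{-ki}\,Y^i=\frac{A(Y/p)}{A(Y)}.
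\end{equation}

Put $g=d(j,0)\,w_2^{-1}hw_2$ in (\ref{local}). After a linear change of the variable $x$, the integrand is $W'(d(j,0)hw_2u(e_2,x))$. The right side is $W''(d(0,-j)h)$. By (\ref{whit}) both sides are sums over $t$ of Hecke eigenfunctions of $h$, so they agree term by term:
$$W'_t(h)\sum_{i+r=j}c_i\,p^{-ki}\omega^i\,p^{-(k+1)r/2}\,b_r
=W''_t(h)\,p^{(k-1)j/2}\omega^{-j}\,b_j .$$
The case $j=0$ gives $W'_t(h)=W''_t(h)$. Since $W_t\ne0$, we can choose $g'$ and $h$ so that this number is non--zero. Cancel it, multiply by $(Y/\omega)^j$, sum over $j\ge0$ and use (\ref{GK}). The result is (\ref{rel}).
\end{proof}

\begin{corollary}\label{necessary}
If $F\in\cA^0$, then every pair $(\pi,\sigma)$ appearing in $|\det|^{-k/2}F_N$ is matched.
\end{corollary}
\begin{proof}
By Lemma \ref{L2} we may assume that $F$ generates an irreducible representation. The zeros and poles of the left side of (\ref{rel}) agree modulo $p^\Z$. As $|\alpha|=|\beta|=1$, this forces $\{\omega\alpha,\omega\beta\}=\{\alpha,\beta\}$, that is, $B(Y/\omega)=B(Y)$. Hence
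$$A_0(Y)=\prod_{i=0}^{k-1}B\bigl(p^{(k-1)/2-i}Y\bigr)$$
also satisfies (\ref{rel}). The rational function $A/A_0$ is invariant under $Y\mapsto Y/p$ and equals $1$ at $0$, so $A=A_0$. This gives the required eigenvalues for $t^{-1}$, which has the same eigenvalues as $t$.
\end{proof}

\ex In level $1$, the trace of $t$ shows that the $p$--neighbour operator acts on $\sigma$ by $a_p(f)(p^k-1)/(p-1)$. For $\Phi_{12}$ we have $f=\Delta$, and $\sigma$ is $\pm1$ on the two oriented Leech lattices and $0$ elsewhere. At $p=2$ the formula gives $-24\cdot4095=-98280$. Indeed, the $2$--neighbours of the Leech lattice without roots are its mirror images in the $98280$ pairs of minimal vectors.

\chapter{The Theta Lifts of Constants}

In this chapter we find a complement to $\cS^0$ in $\cS$.

\section{The Lifts}

Let $L\subset V$ be an even lattice and let $c=\sum c_\gamma\ee_\gamma\in\C[L^*/L]$ be invariant under the Weil representation. Then $c$ is a vector--valued modular form of weight $0$, and \cite[Theorem 14.3]{B2} lifts it to an element of $\cS$. We use two consequences of the Fourier expansion given there.
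\begin{enumerate}
\item[(a)] In any boundary value of the lift, the $m$th coefficient for $m\ge1$ has the form $\sum_{dl=m}d^{k-1}b(d,l)$, with $b$ periodic in both variables.
\item[(b)] Suppose $L=\II_{1,1}\oplus L_1$. At the corresponding cusp, a primitive norm zero vector $\lambda\in L_1^*$ in the positive cone has coefficient $c_\lambda$.
\end{enumerate}
Let $\cE$ be the span of these lifts over all $L$ and $c$. It is stable under $\OO^+(V)$.

\begin{lemma}\label{lifts}
$\cE\ne0$ and $\cE\cap\cS^0=0$.
\end{lemma}
\begin{proof}
Let $a(m)$ be the coefficients of a boundary value of an element of $\cE$. By (a), $a(pm)=(1+p^{k-1})a(m)$ for all large primes $p$ congruent to $1$ modulo the period. If the boundary value is a cusp form, Deligne's bound forces $a(m)=0$. This proves the second claim.

Let $L_0\subset V_0$ be an even lattice, let $\ell>1$ be a multiple of its level, and put $L_1=\II_{1,1}(\ell)\oplus L_0$. The Weil representations of both summands factor through $\SL_2(\Z/\ell\Z)$. For the first summand use the basis
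$$\delta_{x,b}=\frac1\ell\sum_{y\bmod\ell}e^{2\pi iby/\ell}\,\ee_{(x,y)}.$$
The standard generators act by $T\delta_{x,b}=\delta_{x,b+x}$ and $S\delta_{x,b}=\delta_{b,-x}$. So $T$ fixes $\delta_{0,1}\otimes\ee_0$, and
$$c=\sum_{\gamma\in\SL_2(\Z/\ell\Z)/\langle T\rangle}\gamma(\delta_{0,1}\otimes\ee_0)$$
is invariant. Only the $\ell$ cosets of the elements $T^bS$ contribute to the coefficient of $\ee_{(1,0)}\otimes\ee_0$. This coefficient is therefore $\langle S\ee_0,\ee_0\rangle\ne0$. The class in question contains a primitive norm zero vector, which we may take to be in the positive cone. By (b), the lift of $c$ on $\II_{1,1}\oplus L_1$ is non--zero.
\end{proof}

\section{The Constant Term}

\begin{lemma}\label{mu}
Only $\mu=\chi$ appears in {\rm(\ref{const})}.
\end{lemma}
\begin{proof}
Let $F$ generate an irreducible representation, and suppose that the $(\mu,\eta)$ component of $F_{N_1}$ is non--zero. After twisting we may take $\eta=1$. The function $F_{N_1}$ is the constant term of $F_N$ along $\GL_2$. So for almost all $p$ the parameter with
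$$\alpha=\mu(p)p^{-(k-1)/2},\qquad\beta=p^{(k-1)/2}$$
and with $t$ belonging to the trivial representation occurs in $F_N$. The eigenvalues of $t$ are $\chi(p)$ and the numbers $p^j$ with $|j|\le k-1$. Letting $Y\to\infty$ in (\ref{rel}) gives $\mu(p)^2=1$. After cancelling $(1-p^{-k}Y)/(1-p^{k-1}Y)$, equation (\ref{rel}) becomes
$$\frac{1-\chi(p)Y/p}{1-\chi(p)Y}=\frac{1-\mu(p)Y/p}{1-\mu(p)Y}.$$
Hence $\mu(p)=\chi(p)$ for almost all $p$.
\end{proof}

\begin{lemma}\label{socle}
$I(\chi)$ has at most one irreducible subrepresentation.
\end{lemma}
\begin{proof}
Consider a local factor $I_p$, which is a representation of $\SO(V)(\Q_p)$. The group $P_1$ has three orbits on isotropic lines, so the normalized Jacquet module of $I_p$ along $N_1$ has a filtration with three pieces. The $\GL_1$ which scales $e_1$ acts on them by $\chi|\cdot|^{-1}$, $|\cdot|^{-k}$ and $\chi|\cdot|$. The first piece is one dimensional and is given by evaluation at the identity. As $k\ge2$, its character occurs only once.

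Evaluation at the identity is non--zero on every non--zero subrepresentation. Since the Jacquet functor is exact, $I_p$ has a unique irreducible subrepresentation $\Theta_p$. An irreducible subrepresentation of $I(\chi)$ is semisimple under each $G(\Q_p)$, so it must be $\bigotimes_p\Theta_p$.
\end{proof}

\begin{theorem}\label{eis}
$\cS=\cE\oplus\cS^0$.
\end{theorem}
\begin{proof}
By Lemmas \ref{L2}, \ref{mu} and \ref{socle}, the map $F\mapsto F_{N_1}$ embeds $\cA/\cA^0$ in $\bigoplus_\eta\Theta\otimes(\eta\circ\nu)$ for one irreducible representation $\Theta$.

The summands are pairwise non--isomorphic. Indeed, if $\Theta\otimes(\eta\circ\nu)\cong\Theta$ then $\eta^2=1$ by the action of $C$. The twist then multiplies the eigenvalues of the Satake parameter by $\eta(p)$. These eigenvalues are $\chi(p)$, $\chi(p)p^{\pm1}$ and $p^j$ for $|j|\le k$. Only one has absolute value $p^k$, so $\eta=1$.

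The forms with all components in $\cE$ make up a subrepresentation of $\cA$ that is stable under twisting. By Lemma \ref{lifts} it is non--zero and meets $\cA^0$ trivially. Its image therefore contains one summand, and hence all of them. So it is a complement to $\cA^0$. Taking components gives the theorem.
\end{proof}

\chapter{Eisenstein Series}

We now prove the converse of Corollary \ref{necessary} and identify $\cS^0$.

\section{The Residual Spectrum}

For a pair $(\pi,\sigma)$ let $I(\pi,\sigma,s)$ be the representation of $G(\A)$ obtained by normalized induction from $\pi|\det|^s\otimes\sigma$. A flat section $\varphi_s$ gives an Eisenstein series
$$E(\varphi,s)(g)=\sum_{\gamma\in P(\Q)\backslash G(\Q)}\varphi_s(\gamma g),$$
continued meromorphically in $s$. Its constant term along $N_1$ is zero. Its constant term along $N$ is $\varphi_s+\cM(s)\varphi_s$, where
$$\cM(s):I(\pi,\sigma,s)\longrightarrow I(\pi',\sigma',-s)$$
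is the standard intertwining operator and $(\pi',\sigma')$ is the Weyl conjugate pair. We have $[\pi']=[\pi]$. Passing to the conjugate pair inverts $\alpha,\beta$ and preserves the eigenvalues of $t$. So one pair is matched exactly when the other is.

We use the following results of Langlands for maximal parabolic subgroups \cite[IV.3 and V.3]{MW}. They hold for all cuspidal representations of $M(\A)$ that are trivial on the connected split centre of $M(\R)$.
\begin{enumerate}
\item[(E1)] The poles of $E$ at points $s>0$ are simple and are those of $\cM(s)$. The residues are square integrable, and a sum of residues is determined by its constant term along $N$.
\item[(E2)] A square integrable automorphic form that is orthogonal to cusp forms and has no constant term along $N_1$ is a finite sum of such residues.
\end{enumerate}

\section{The Real Place}

Let $K_\infty$ be the stabilizer of $\C z_0$ in $G(\R)$. Its image in $\SO(V)(\R)$ is $\SO(2)\times\SO(2k+2)$. A vector has {\it weight $k$} if it transforms under $K_\infty$ like the elements of $\cA$. It is {\it holomorphic} if it is annihilated by $\mathfrak p^-$.

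The real component of $I(\pi,\sigma,s)$ is the representation $I_\infty(s)$ induced from $D_k|\det|^s\otimes1$, where $D_k$ is the discrete series of weight $k$. As $\SO(V_0)(\R)$ is compact, $D_k\otimes1$ is tempered. By the Langlands classification \cite[IV.4]{BW}, $\cM_\infty(s)$ is holomorphic at $s_0$, and its image there is the unique irreducible submodule $J$ of $I_\infty(-s_0)$.

\begin{lemma}\label{real}
The weight $k$ vectors of $J$ form a line, and they are holomorphic.
\end{lemma}
\begin{proof}
Let $f$ be the newform of $\pi$, and realize $D_k$ in functions on $\GL_2(\R)$ by means of $f$. Extend the function
$$(z,e_1)^{-k}f\bigl((z,e_2)/(z,e_1)\bigr)$$
on $\cD^+$ by zero to $\cD$, and evaluate it at $z=gz_0$. The resulting function $v(g)$ is holomorphic of weight $k$ and left invariant under $N(\R)H(\R)$. On $\GL_2(\R)$ it is $|\det|^{k/2}$ times the lowest weight vector of $D_k$. Since $k/2-(2k+1)/2=-s_0$, we have $v\in I_\infty(-s_0)$.

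We claim that the $\mathfrak g$--module $U$ generated by $v$ is irreducible. It is a quotient of $\mathrm{Sym}(\mathfrak p^+)\otimes v$. Its $K_\infty$--types are therefore indexed by pairs $i,j\ge0$, with weight $k+j+2i$ for $\SO(2)$ and harmonic polynomials of degree $j$ for $\SO(2k+2)$. A non--zero submodule contains a type annihilated by $\mathfrak p^-$. Comparing its Casimir eigenvalue with that of $v$ gives
$$(j+2i-1)^2+(j+k)^2=1+k^2.$$
So $j=0$ and $i\le1$. If $i=1$ we have a holomorphic vector of scalar weight $k+2$. Its restriction to $\GL_2(\R)$ is a holomorphic vector of weight $k+2$ in $D_k$, hence zero. As $G(\R)=P(\R)K_\infty$, the vector itself is zero. Thus $i=0$ and the submodule contains $v$, which proves the claim.

The other component of the maximal compact subgroup of $\SO(V)(\R)$ carries $U$ to a module $U'$ with negative weights. So $U\oplus U'$ is irreducible and must be $J$. Its weight $k$ vectors are the multiples of $v$.
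\end{proof}

\begin{corollary}\label{holo}
If $\varphi$ has weight $k$, the residue of $E(\varphi,s)$ at $s_0$ lies in $\cA^0$, and its components lie in $\cS[\pi]$.
\end{corollary}
\begin{proof}
The constant term of the residue is the residue of $\cM(s)\varphi_s$. At the real place this lies in $J$ and has weight $k$, so it is annihilated by $\mathfrak p^-$. By (E1) the residue itself is annihilated by $\mathfrak p^-$. Its boundary values come from $\pi'$.
\end{proof}

\section{The Pole}

\begin{lemma}\label{pole}
If $(\pi,\sigma)$ is matched, then $E(\varphi,s)$ has a pole at $s_0$ for some $\varphi$ of weight $k$.
\end{lemma}
\begin{proof}
Let $\Sigma$ be a large finite set of places, and take $\varphi=\bigotimes\varphi_v$ spherical outside $\Sigma$. For $p\notin\Sigma$, the Gindikin--Karpelevich formula shows that $\cM_p(s)$ multiplies the spherical vector by
$$\frac{\det(1-\alpha p^{-s-1}t)\det(1-\beta p^{-s-1}t)}{\det(1-\alpha p^{-s}t)\det(1-\beta p^{-s}t)}\cdot\frac{1-\alpha\beta p^{-2s-1}}{1-\alpha\beta p^{-2s}}.$$
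The product of the second factors is holomorphic and non--zero for $\mathrm{Re}\,s>1/2$. The first factor telescopes because the pair is matched. Using $\{\alpha,\beta\}=\{\alpha^{-1},\beta^{-1}\}$, its product over $p\notin\Sigma$ is
$$\frac{L^\Sigma\bigl(s-\frac{k-1}2,\ \pi\times\pi^\vee\bigr)}{L^\Sigma\bigl(s+\frac{k+1}2,\ \pi\times\pi^\vee\bigr)}.$$
The Rankin--Selberg $L$--function has a simple pole at $1$ and is finite and non--zero at $k+1$. So this quotient has a pole at $s_0$.

For a prime $p\in\Sigma$ take $\varphi_p$ with small support in the open Bruhat cell, so that $\cM_p(s)\varphi_p$ does not vanish at $s_0$. By Lemma \ref{real} there is $\varphi_\infty$ of weight $k$ with $\cM_\infty(s_0)\varphi_\infty\ne0$. Then $\cM(s)\varphi_s$ has a pole at $s_0$, and so does $E(\varphi,s)$.
\end{proof}

\begin{theorem}\label{main}
Let $V$ be any rational quadratic space of signature $(2,2k+2)$ with $k\ge2$. The space of singular weight forms, for all arithmetic groups, is
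$$\cS=\cE\oplus\bigoplus_{[\pi]}\cS[\pi].$$
\begin{enumerate}
\item[\rm i.] $\cS[\pi]$ is spanned by the components of the residues at $s=(k+1)/2$ of the weight $k$ Eisenstein series attached to matched pairs $(\pi_1,\sigma)$ with $\pi_1\in[\pi]$.
\item[\rm ii.] A pair gives a non--zero residue of this kind if and only if it is matched.
\item[\rm iii.] If $k$ is even and $\det V$ is not a square, then $\cS=\cE$. If $k$ is odd, then $\cS[\pi]=0$ unless $\pi$ has complex multiplication by $\Q(\sqrt{-\det V})$.
\end{enumerate}
\end{theorem}
\begin{proof}
One direction of (ii) is Lemma \ref{pole}. Conversely, a non--zero residue lies in $\cA^0$ by Corollary \ref{holo}. By Corollary \ref{necessary} the conjugate pair is matched, and hence so is the given pair.

Let $F\in\cA^0$. By Lemma \ref{L2} and (E2), it is a sum of residues. Its constant term lies in a sum of spaces $I(\pi',\sigma',-s_0)$. The residues at other points, or from representations with another real component, therefore have constant terms adding up to zero. By (E1) they may be discarded. After averaging over $K_\infty$ we may assume that all sections have weight $k$. With Corollary \ref{holo} this proves (i) and shows that $\cS^0=\bigoplus\cS[\pi]$. Theorem \ref{eis} completes the decomposition, and (iii) follows from Lemma \ref{cm}.
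\end{proof}

\ex Let $k=2$ and let $V_0$ be similar to the norm form of a definite quaternion algebra $\mathcal B$. Take $\pi$ with trivial central character and square integrable at the primes ramified in $\mathcal B$. Pull back its Jacquet--Langlands transfer along one of the two maps $\SO(V_0)\to\mathcal B^\times/\GL_1$. Any constituent $\sigma$ is matched with $\pi$, so $\cS[\pi]\ne0$.

\chapter{Existence of Matched Pairs}

This is the only chapter that uses Arthur's classification.

\section{Quasi--Split Spaces}

We need the following special case of the multiplicity formula.

\begin{theorem}[Arthur \cite{Ar}, Ta\"\i bi \cite{Ta}; for level $1$ see also {\cite[Chapter 8]{CL}}]\label{AT}
Suppose that $\SO(V_0)$ is quasi--split over every $\Q_p$. Let $\Psi$ be a discrete Arthur parameter for its quasi--split inner form, with trivial component group and with the infinitesimal character of the trivial representation. Then $\SO(V_0)$ has an automorphic representation, trivial at infinity, with the Satake parameters of $\Psi$ at almost all primes.

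Suppose also that $V_0$ contains an even unimodular lattice, that $\Psi$ is unramified everywhere and that its summands have even dimension. Then the level $1$ forms with this property make up a space of dimension $2$, and they have the Satake parameters of $\Psi$ at every prime.
\end{theorem}

Here Satake parameters are compared up to conjugacy in $\OO_{2k}(\C)$.

\begin{theorem}\label{exist}
Suppose that $\SO(V)$ is quasi--split over every $\Q_p$. Then $\cS[\pi]$ contains a non--zero form for a congruence subgroup of $\SO(V)$ if and only if $[\pi]$ contains a self--dual representation with central character $\chi$.
\end{theorem}
\begin{proof}
Let $\pi$ be self--dual with central character $\chi$. If $k$ is odd then $\chi\ne1$, so $\pi$ is of orthogonal type. If $k$ is even then $\chi=1$ and $\pi$ is of symplectic type, since a newform of weight at least $2$ is not fixed by an even quadratic twist. In both cases $\Psi=\pi\boxtimes\mathrm{Sym}^{k-1}$ is orthogonal of dimension $2k$ and determinant $\chi$. It has a single summand, so its component group is trivial. Its infinitesimal character is $(k-1,\dots,1,0)$. Theorem \ref{AT} gives $\sigma$ on $\SO(V_0)$ matched with $\pi$, and the residues of Theorem \ref{main} are forms on $\SO(V)(\A)$.

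Conversely, a form for a congruence subgroup of $\SO(V)$ extends by zero to $\SO(V)(\A)$. A pair in its constant term is matched with $\xi=1$. By the proof of Lemma \ref{cm}, its $\GL_2$ part is self--dual, with central character $\chi$ if $k$ is odd. If $k$ is even then $\chi=1$, and the central character is trivial for the reason just given.
\end{proof}

\section{Unimodular Lattices}

Let $4\mid k$ and $L=\II_{2,2k+2}$. Let $X$ be the set of classes of oriented definite even unimodular lattices of rank $2k$. The level $1$ forms on $\SO(V_0)$ are the functions on $X$. For such a function $\sigma$ and $f\in S_k(\SL_2(\Z))$, put
$$F_{f,\sigma}(Z)=\sum_\rho\sigma(\rho^\perp/\rho)\,f\bigl((\rho,Z)\bigr).$$
Here $\rho$ runs over the primitive norm zero vectors in the positive cone of $\II_{1,2k+1}$, and $Z$ lies in the tube domain. A fixed orientation of $\II_{1,2k+1}$ orients each lattice $\rho^\perp/\rho$.

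\begin{theorem}\label{unimodular}
The singular weight forms for $\OO^+(L)$ with trivial character make up a space of dimension $\dim M_k(\SL_2(\Z))$. Those with character $\det$ make up a space of dimension $\dim S_k(\SL_2(\Z))$.

More precisely, for each normalized cuspidal eigenform $f$ there are functions $\sigma_f^\pm$ on $X$ matched with $f$, even and odd under reversal of orientation, each unique up to a scalar. The forms $F_{f,\sigma_f^-}$ are a basis of the second space. The forms $F_{f,\sigma_f^+}$ and the lift of the constant $1$ are a basis of the first.
\end{theorem}
\begin{proof}
The group $\SO^+(L)$ has one orbit of isotropic lines, so $\cS^0$ has codimension at most $1$ among its singular weight forms. The lift of $1$ is a complement, by (b) and Lemma \ref{lifts}, and it has trivial character.

Forms for $\SO^+(L)$ correspond to adelic forms fixed by $\SO(L\otimes\widehat\Z)$. By the proof of Theorem \ref{main}, those in $\cS^0$ are the residues of spherical sections attached to matched pairs of level $1$. By Theorem \ref{AT}, the functions on $X$ matched with $f$ form a plane $X_f$, and they are matched at every prime.

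The proof of Lemma \ref{pole} now applies with $\Sigma=\{\infty\}$. It shows that the residue of $\cM(s)$ acts on the spherical sections attached to $f\otimes X_f$ as a non--zero scalar times Weyl conjugation. This is an automorphism of $f\otimes X_f$. So the constant terms that occur are exactly the elements of $\bigoplus_ff\otimes X_f$. The form with constant term $f\otimes\sigma$ has Fourier expansion $F_{f,\sigma}$.

Since $k$ is even, $t$ has no eigenvalue $\pm1$. Its class in $\SO_{2k}(\C)$ is therefore moved by the outer automorphism. So reversal of orientation exchanges the two Hecke eigenlines of $X_f$, and has both eigenvalues $\pm1$ on $X_f$. A reflection of $\II_{1,2k+1}$ acts on $F_{f,\sigma}$ by reversing the orientation in $\sigma$. The theorem follows.
\end{proof}

\ex For $k=12$ there are exactly three independent forms: the lift of $1$, the form $\Phi_{12}$, and $F_{\Delta,\sigma_\Delta^+}$. The standard $L$--function of the last two is $\prod_{i=-1}^{12}L(\Delta,s+i)$. For $k=16$ there is, up to a scalar, one form of weight $16$ and character $\det$ on $\II_{2,34}$. It vanishes on the mirror of every root.

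\nb When $L(f,k/2)\ne0$ the function $\sigma_f^+$ can be obtained from the Ikeda lift and B\"ocherer's theorem on theta series \cite[Chapter 7]{CL}. In that case $\cS[\pi]\ne0$ follows without Arthur's classification.

\chapter{Infinite Products}

Call a non--zero $F\in\cS$ a {\it product} if its zero set is a union of rational quadratic divisors $\lambda^\perp$. Every holomorphic Borcherds product of singular weight is of this kind.

\begin{theorem}[Wang--Williams \cite{WW}]\label{ww}
A product $F\in\cS$ has only simple zeros. If it vanishes on $\lambda^\perp$, then the reflection in $\lambda$ sends $F$ to $-F$.
\end{theorem}

\begin{theorem}\label{products}
Let $F\in\cS$ be a product.
\begin{enumerate}
\item[\rm i.] If $F$ has a non--zero constant term at some cusp, then it is a linear combination of theta lifts of constants.
\item[\rm ii.] Otherwise $F\in\cS[\pi]$ for a single class $[\pi]$. In this case $\det V$ is a square if $k$ is even, and $\pi$ has complex multiplication by $\Q(\sqrt{-\det V})$ if $k$ is odd.
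\end{enumerate}
\end{theorem}
\begin{proof}
Write $F=\sum F_i$ according to Theorem \ref{main}. The summands of that decomposition are stable under $\OO^+(V)$. So if $F$ vanishes on $\lambda^\perp$, each $F_i$ changes sign under the reflection in $\lambda$ and also vanishes on $\lambda^\perp$. The zeros of $F$ are simple, so $F_i/F$ is a holomorphic form of weight $0$. By the Koecher principle it is constant. Hence only one $F_i$ is non--zero. The remaining claims are Theorem \ref{main}(iii).
\end{proof}

In particular, each boundary value of a product is an eigenfunction of $T_p$ for all primes $p$ congruent to $1$ modulo a suitable integer.

\ex Barnard's table \cite[Appendix D]{Ba} has a product on $\II_{2,6}(5^{+3})$. Here $k=2$ and the determinant is not a square, so this product must be a combination of lifts of constants. Its $\eta$--product $\eta(\tau)^5/\eta(5\tau)$ is indeed an Eisenstein series. The product on $\II_{2,8}(7^{+5})$ has the cuspidal boundary value $\eta(\tau)^3\eta(7\tau)^3$. This has complex multiplication by $\Q(\sqrt{-7})$, as the theorem requires.

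\medskip\noindent{\bf Question.} Which of the spaces $\cS[\pi]$ contain a product? Barnard's conjecture predicts that $[\pi]$ must contain the $\eta$--product of an element of Conway's group.

\begin{thebibliography}{SWW}
\bibitem[Ar]{Ar} J. Arthur, {\it The endoscopic classification of representations}, AMS Colloquium Publications 61, 2013.
\bibitem[Ba]{Ba} A. G. Barnard, {\it The singular theta correspondence, Lorentzian lattices and Borcherds--Kac--Moody algebras}, Ph.D. thesis, Berkeley, 2003, arXiv:math/0307102.
\bibitem[B1]{B1} R. E. Borcherds, Automorphic forms on $\OO_{s+2,2}(\R)$ and infinite products, Invent. Math. 120 (1995).
\bibitem[B2]{B2} R. E. Borcherds, Automorphic forms with singularities on Grassmannians, Invent. Math. 132 (1998).
\bibitem[BFW]{BFW} R. E. Borcherds, E. Freitag and R. Weissauer, A Siegel cusp form of degree 12 and weight 12, J. Reine Angew. Math. 494 (1998).
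\bibitem[BW]{BW} A. Borel and N. Wallach, {\it Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., AMS, 2000.
\bibitem[CL]{CL} G. Chenevier and J. Lannes, {\it Automorphic forms and even unimodular lattices}, Springer, 2019.
\bibitem[Fr]{Fr} E. Freitag, {\it Singular modular forms and theta relations}, Lecture Notes in Math. 1487, 1991.
\bibitem[GRS]{GRS} D. Ginzburg, S. Rallis and D. Soudry, {\it The descent map from automorphic representations of $\GL(n)$ to classical groups}, World Scientific, 2011.
\bibitem[Ik]{Ik} T. Ikeda, On the lifting of elliptic cusp forms to Siegel cusp forms of degree $2n$, Ann. of Math. 154 (2001).
\bibitem[JLZ]{JLZ} D. Jiang, B. Liu and L. Zhang, Poles of certain residual Eisenstein series of classical groups, Pacific J. Math. 264 (2013).
\bibitem[Ki]{Ki} P. Kiefer, Orthogonal Eisenstein series at harmonic points and modular forms of singular weight, arXiv preprint.
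\bibitem[Kn]{Kn} M. Kneser, Normalteiler ganzzahliger Spingruppen, J. Reine Angew. Math. 311/312 (1979).
\bibitem[La]{La} R. P. Langlands, {\it Euler products}, Yale University Press, 1971; for quasi--split groups see F. Shahidi, {\it Eisenstein series and automorphic $L$--functions}, AMS, 2010.
\bibitem[LW]{LW} J. Li and H. Wang, Finiteness of strongly reflective modular forms, arXiv:2611.16819.
\bibitem[Ma]{Ma} Y. Martin, Multiplicative $\eta$--quotients, Trans. Amer. Math. Soc. 348 (1996).
\bibitem[MW]{MW} C. M\oe glin and J.-L. Waldspurger, {\it Spectral decomposition and Eisenstein series}, Cambridge University Press, 1995.
\bibitem[Sch]{Sch} N. R. Scheithauer, On the classification of automorphic products and generalized Kac--Moody algebras, Invent. Math. 164 (2006).
\bibitem[SWW]{SWW} K. Sun, H. Wang and B. Williams, Singular automorphic products and BKM algebras, arXiv:2609.15658.
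\bibitem[Ta]{Ta} O. Ta\"\i bi, Arthur's multiplicity formula for certain inner forms of special orthogonal and symplectic groups, J. Eur. Math. Soc. 21 (2019).
\bibitem[WW]{WW} H. Wang and B. Williams, On the non--existence of singular Borcherds products, arXiv:2301.13367.
\bibitem[We]{We} M. H. Weissman, The Fourier--Jacobi map and small representations, Represent. Theory 7 (2003).
\end{thebibliography}
\end{document}
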